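\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lift}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ex}{\mathbf{E}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\rep}{rep}

\title{A Fourth-Root Bound on the Maximum Load of\\ Linear Hashing via Energy Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The Carter--Wegman function $((ax+t)\bmod p)\bmod n$ is the textbook way to hash $n$ keys into $n$ bins, and the expected size of its fullest bin is a long-standing open problem. The best known upper bound is $\widetilde O(n^{1/3})$, due to Knudsen (FOCS~'16). The same exponent has stood since the work of Konyagin, Ruzsa and Schlag (2000) on a question of Koml\'os and Ruzsa about dilates of integer sets modulo one.

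We show that $1/3$ is not the right exponent. Our proof adapts the \emph{energy reduction} that Abboud, Bringmann and Fischer, and independently Jin and Xu, developed for 3-SUM. It gives the following unconditional bounds.
\begin{itemize}
\item \emph{Linear hashing:} For every $\eps>0$ and every set of $n$ keys, the expected maximum load is $O(n^{1/4+\eps})$, provided that $p\ge n^{C}$ for a constant $C=C(\eps)$. The bound also holds if $p$ is at least $n$ times the universe size, or if $p$ is a random prime between the universe size and its double.
\item \emph{Dilates modulo one:} For every set $X$ of $n$ integers and most real $\theta$, no interval of length $1/n$ contains more than $n^{1/4+o(1)}$ of the numbers $\theta x\bmod 1$ with $x\in X$.
\end{itemize}
Up to the $\eps$, linear hashing thus matches the guarantee of 4-wise independence, although it is not even 3-wise independent. The main structural step shows that, outside a rare event, a bin with substantially more than $n^{1/4}$ keys has a large part inside one arithmetic progression of polynomial length.
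\end{abstract}

\section{Introduction}

A hash function distributes a set of keys among a number of bins. Its \emph{maximum load} is the number of keys in the fullest bin, which governs the slowest operation in a hash table with chaining. The best-known construction is that of Carter and Wegman~\cite{CW79}. To hash keys from $\{0,\dots,u-1\}$ into $m$ bins, one fixes a prime $p\ge u$, draws $a,t\in\F_p$ uniformly and independently, and sets
\[
h(x)=((ax+t)\bmod p)\bmod m .
\]
We call this \emph{linear hashing}. Two keys collide with probability $O(1/m)$, so for $n$ keys and $m=n$ bins the expected maximum load is $O(\sqrt n)$. A fully random function achieves $\Theta(\log n/\log\log n)$. Where linear hashing lies between these bounds is still unknown.

Pairwise independence alone cannot give more than $O(\sqrt n)$, and neither can linearity. Alon, Dietzfelbinger, Miltersen, Petrank and Tardos~\cite{ADMPT99} showed that a random linear map $\F_n^2\to\F_n$ can have expected maximum load $\Omega(\sqrt n)$ when the prime power $n$ is a square, and $\Omega(n^{1/3})$ otherwise. Random matrices over $\F_2$, on the other hand, are optimal~\cite{JKZ25}.

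For the Carter--Wegman function, Knudsen~\cite{Knudsen19} proved the upper bound $O((n\log n)^{1/3})$. Earlier, Konyagin, Ruzsa and Schlag~\cite{KRS00}, building on Alon and Peres~\cite{AP92}, had obtained $n^{1/3+o(1)}$ for the real analogue $x\mapsto\theta x\bmod 1$. The two models are equivalent when $p$ is large~\cite{Westover23,BCKKW26}. The lower bound was recently raised to $\exp(\Omega(\log n/\log\log n))$ by Bakshi, Conway, Koml\'os, Kuszmaul and Westover~\cite{BCKKW26} and independently by Zamir~\cite{Zamir26}. Bakshi \emph{et al.} also showed that an upper bound of $n^{o(1)}$ would imply the Kakeya conjecture for upper Minkowski dimension.

So two different arguments stop at the exponent $1/3$, and for the closely related maps $\F_n^2\to\F_n$ no smaller exponent is possible. This leaves a basic question.

\begin{center}
\emph{Is the maximum load of linear hashing polynomially smaller than $n^{1/3}$?}
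\end{center}

\subsection{This Work: Energy Reduction for Hashing}

We answer the question affirmatively for all primes above a fixed polynomial in $n$.

\paragraph{The Obstacle}
To go below $n^{1/3}$ we count triples of keys that land very close together. Triples do not behave independently under a linear function. If $x,y,z$ form an arithmetic progression and $ax$ is close to $ay$, then $az$ is close to both. The same happens, to a lesser degree, whenever the three keys satisfy a linear equation with small coefficients.

\paragraph{Energy Reduction}
Abboud, Bringmann and Fischer~\cite{ABF23} and Jin and Xu~\cite{JX23} met this kind of dependence when they used linear hashing to turn 3-SUM instances into graphs with few short cycles. They traced it to the \emph{additive energy} of the input, the number of solutions of $x_1+x_2=x_3+x_4$. Their remedy is to split off structured subsets until the energy is small. The structured subsets are handled separately. The remainder has few solutions to linear equations, and so it hashes much like a random set. These works aimed at lower bounds under the 3-SUM conjecture, which has since been refuted~\cite{AVW26}, but the decomposition needs no hypothesis.

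Maximum load suits this approach because it is subadditive: the load of a union is at most the sum of the loads of its parts. We design an energy reduction in which both parts have load about $n^{1/4}$.

\begin{theorem}[Maximum Load of Linear Hashing]\label{thm:main}
For every $\eps>0$ there is a constant $C$ with the following property. Let $n\le m$, let $p\ge n^C$ be prime, and let $X\subseteq\F_p$ be any set of $n$ keys. Then the expected maximum load of linear hashing on $X$ is at most
\[
C n^{\eps}\Big(1+\big(n^2/m\big)^{1/4}\Big).
\]
In particular, it is $O(n^{1/4+\eps})$ when $m=n$.
\end{theorem}

For comparison, 4-wise independence guarantees $O(n^{1/4})$ when $m=n$, and some 4-wise independent families do no better~\cite{KS15}.

\subsection{New Bounds for Dilates and for Other Moduli}

Koml\'os and Ruzsa asked how evenly a finite set of integers can be spread around the circle by a dilation; see~\cite[Problem~17(4)]{Montgomery94} and~\cite{KRS00}. The exponent $1/3$ was the best known even if one may choose the dilation after seeing the set~\cite{BCKKW26}. We improve it with a random dilation, and with no restriction on the size of the integers.

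\begin{theorem}[Dilates Modulo One]\label{thm:real}
Let $\eps>0$, let $n\le m$, and let $X$ be any set of $n$ integers. Let $M(\theta)$ be the largest number of $x\in X$ for which $\theta x\bmod 1$ lies in a common closed arc of length $1/m$. Then
\[
\int_0^1M(\theta)\,d\theta=O_\eps\Big(n^\eps\big(1+(n^2/m)^{1/4}\big)\Big).
\]
\end{theorem}

This theorem in turn lets us replace the hypothesis $p\ge n^C$ by others that do not involve $\eps$.

\begin{theorem}[Other Moduli]\label{thm:other}
Let $\eps>0$, let $n\le m$, and let $X\subseteq\{0,\dots,u-1\}$ have size $n$. The expected maximum load on $X$ is $O_\eps(n^\eps(1+(n^2/m)^{1/4}))$ for each of the following families.
\begin{enumerate}
\item[(a)] Linear hashing with any prime $p\ge um$.
\item[(b)] Linear hashing with a uniformly random prime $p\in[P,2P]$, for any $P\ge u$.
\item[(c)] The multiply-shift function $x\mapsto\lfloor m\,(ax\bmod 2^w)/2^w\rfloor$ of~\cite{DHKP97}, with $a$ a uniformly random odd residue and $2^w\ge um$.
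\end{enumerate}
\end{theorem}

\paragraph{What Remains Open}
We do not determine the maximum load, and it may well be $n^{o(1)}$. Our theorems also leave out a fixed prime $p<\min(n^C,um)$ with keys chosen adversarially for that prime. There Knudsen's bound remains the best we know.

\subsection{Related Techniques}

Besides the energy reduction of~\cite{ABF23,JX23}, we use three known ideas. Lemma~\ref{lem:amplify} is a version of Knudsen's argument~\cite{Knudsen19}, extended to composite divisors and to arbitrary marked keys. Lemma~\ref{lem:cluster} is the ball-growing method of Awerbuch and Peleg~\cite{AP90}. Lemma~\ref{lem:dilate} is a form in $\F_p$ of the bounds on GCD sums that go back to G\'al~\cite{Gal49} and to Dyer and Harman~\cite{DH86}. We prove all three in the form we need.

\subsection{Outline}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:overview} explains the proof informally. Sections~\ref{sec:background} and~\ref{sec:amplify} develop the tools. Section~\ref{sec:unstructured} treats sets of small energy. Section~\ref{sec:progressions} reduces heavy bins to progressions, and Section~\ref{sec:energy} gives the energy reduction and proves Theorem~\ref{thm:main}. Section~\ref{sec:transfer} derives Theorems~\ref{thm:real} and~\ref{thm:other}.

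\section{Preliminaries}\label{sec:prelim}

We write $\F=\F_p$ and $\F^*=\F\setminus\{0\}$. For $z\in\F$, let $\lift z$ be its integer representative in $(-p/2,p/2]$, and let $\|z\|=|\lift z|/p$. From now on, multipliers $a$ and $c$ are uniform in $\F^*$ unless we say otherwise. For $z\ne0$ and $\sigma>0$ we have
\begin{equation}\label{eq:one}
\Pr_a\big(\|az\|\le\sigma\big)=O(\sigma).
\end{equation}
We write $\tau(k)$ for the number of positive divisors of $k$, and $\pi_Q$ for the number of primes in $[Q,2Q]$. We use the divisor bound $\tau(k)=k^{o(1)}$ and Chebyshev's bound $\pi_Q=\Omega(Q/\log Q)$.

\paragraph{Windows}
A \emph{window} is a set $\beta+\{0,1,\dots,\lfloor p/m\rfloor\}\subseteq\F$. Let $M_a(X)$ be the largest number of keys $x\in X$ for which $ax$ lies in a common window. Clearly $M_a(X\cup X')\le M_a(X)+M_a(X')$. Put
\[
K=\max\big\{1,(n^2/m)^{1/4}\big\}.
\]

\begin{theorem}[Load of Windows]\label{thm:window}
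For every $\eps>0$ there is a constant $C$ such that $\Ex_aM_a(X)\le Cn^\eps K$ whenever $n\le m$, $p\ge n^C$ is prime, and $X\subseteq\F$ has at most $n$ elements.
\end{theorem}

This implies Theorem~\ref{thm:main}. Indeed, the multiplier $a=0$ contributes $n/p\le1$ to the expectation. For $a\ne0$ and $m\ge p$ the function $h$ is injective. For $a\neq0$ and $m<p$, the keys in bin $i$ satisfy $ax+t=i+jm$ with $0\le j\le p/m$, so multiplication by $a/m\in\F^*$ sends them into one window.

Windows shrink as $m$ grows, so in proving Theorem~\ref{thm:window} we may assume that $n\le m\le n^2$. Then $K^4=n^2/m$ and $1\le K\le n^{1/4}$.

\paragraph{Asymptotic Conventions}
If Theorem~\ref{thm:window} failed for some $\eps$, then taking $C=1,2,3,\dots$ would give a sequence of counterexamples. Since $M_a(X)\le n$, this sequence would satisfy
\[
n\to\infty\qquad\text{and}\qquad \log p/\log n\to\infty .
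\]
In Sections~\ref{sec:background}--\ref{sec:energy} we work far enough along such a sequence, and every set of keys has at most $n$ elements. A quantity is \emph{polynomial} if its absolute value is $n^{O(1)}$. Thus two polynomial integers that are congruent modulo $p$ are equal, and a nonzero polynomial integer has $n^{o(1)}$ divisors. We fix a constant $0<\gamma<1/10$ and set
\[
q=n^\gamma,\qquad \kappa=\lceil1/\gamma\rceil,\qquad U=n^{4\cdot3^\kappa}.
\]
We write $A\lesssim B$ for $A\le n^{o(1)}B$. The $o(1)$ may depend on $\gamma$ and on the exponents of quantities assumed to be polynomial. It is uniform in all other choices.

\paragraph{Heights}
The \emph{height} $\hgt(\rho)$ of $\rho\in\F^*$ is the least value of $\max(|r|,|s|)$ over all ways to write $\rho=r/s$ with integers $r,s$. We have $\hgt(1/\rho)=\hgt(\rho)$ and $\hgt(\rho\rho')\le\hgt(\rho)\hgt(\rho')$. Ratios of small height lift to the integers:
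\begin{equation}\label{eq:exact}
\text{if }\ \|az\|,\|az'\|\le\sigma\ \text{ and }\ z'/z=r/s\ \text{ with }\ |r|,|s|\le\frac1{3\sigma},\quad\text{then}\quad s\lift{az'}=r\lift{az}.
\end{equation}
This holds because the two sides are congruent and have absolute value at most $p/3$.

\paragraph{Additive Energy}
Let $\rep_X(z)$ be the number of pairs $(x,y)\in X^2$ with $x-y=z$. The additive energy is $E(X)=\sum_z\rep_X(z)^2\le n^3$. Write $e(z)=\exp(2\pi iz/p)$ and $f(\xi)=\sum_{x\in X}e(x\xi)$. The function $|f|$ is even and at most $n$. For $\xi$ uniform in $\F$, Parseval's identity gives
\begin{equation}\label{eq:moments}
\Ex_\xi|f(\xi)|^2=|X|\le n,\qquad \Ex_\xi|f(\xi)|^4=E(X).
\end{equation}
For a function $g$ on $\F$ or $\F^*$ we write $\|g\|_2^2=\sum_z|g(z)|^2$.

\section{Technical Overview}\label{sec:overview}

This section is informal. We take $m=n$, ignore small powers of $n$, and suppose that a typical multiplier puts $L$ keys into one window. The goal is to show that $L\le n^{1/4}$.

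\subsection{From One Heavy Bin to Many Close Triples}

We begin with Knudsen's argument. Sort the $L$ keys in a window of $a$ by their position modulo some $b$ slightly smaller than $L$. Under the multiplier $a/b$, the keys of each residue class lie within distance $\sigma\approx1/(nL)$ of each other. A typical multiplier arises as $a/b$ for about $L$ values of $b$, and the classes obtained from different values of $b$ hardly overlap. So a typical multiplier has about $L^2$ tight groups of keys. The expected number of $\sigma$-close pairs is $n^2\sigma=n/L$, which gives $L^3\le n$.

Each group also contains a close triple. If triples were independent, there would be $n^3\sigma^2=n/L^2$ close triples, and we would get $L^4\le n$. In fact a triple $(x,y,z)$ is close with probability about $\sigma^2+\sigma/H$, where $H$ is the height of $(z-x)/(y-x)$. The rest of the proof deals with the second term.

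\subsection{The Unstructured Part}

Suppose that $E(X)\le n^3/K^2$, where $K=n^{1/4}$. A triple of height at most $H$ solves one of about $H^2$ linear equations. By treating these equations together, we show that for $H\le K$ there are at most about $Hn^2/K$ such triples. They account for $n^2\sigma/K$ groups.

For larger heights this count is too weak, and we use that a group has many more than three keys. After assigning numerators and denominators to the differences of keys, we find two differences in the group with the same denominator. Their greatest common divisor has few possible values, and it must be hashed $H$ times closer to zero than the group's diameter. This case also accounts for at most $n^2\sigma/K$ groups. Altogether $L^2\le n/L^2+n/(LK)$, so $L\le n^{1/4}$.

\subsection{The Structured Part}

It remains to lower the energy by a factor of $K^2$ while removing a set of load only $K$. The reductions in~\cite{ABF23,JX23} extract structured subsets with the Balog--Szemer\'edi--Gowers theorem. Its polynomial losses are harmless there, but here they would enter the final exponent. Instead we remove all keys that lie in many additive quadruples, and we bound their load in two steps.

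\paragraph{First Step: Heavy Bins Are Progressions}
If $L$ is much larger than $n^{1/4}$, then there are too few triples of very large height to supply $L^2$ groups. So a typical group has a large part in a short progression. We pass from this local statement to the whole window by taking $b$ to be a product of primes of size about $q$ and removing one prime at a time. At each stage the progressions belonging to different primes share two points, and so they merge into a longer one.

\paragraph{Second Step: Progressions Carry Little Energy}
Give each $x\in\F$ a weight equal to the number of solutions of $x+x_1=x_2+x_3$ in $X$. A progression has a majorant with a nonnegative Fourier transform. Using this, we show that the progressions which fit into a window typically have weight at most $\sqrt{nE(X)}$. Such a progression contains at most $\sqrt{n^3/E(X)}$ keys of at least average weight, and this is at most $K$ for as long as the reduction runs.

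The first step is needed for the second. A whole window has average weight $n^2$, and the same reasoning applied to windows would give only $n^3/E(X)$, without the square root.

\section{Background on Heights and Divisors}\label{sec:background}

\subsection{Random Multipliers}

\begin{lemma}[Two Differences]\label{lem:two}
For $z,z'\in\F^*$ and $0<\sigma<1/2$,
\[
\Pr_a\big(\|az\|\le\sigma\text{ and }\|az'\|\le\sigma\big)=O\Big(\sigma^2+\frac{\sigma}{\hgt(z'/z)}\Big).
\]
\end{lemma}
\begin{proof}
The map $a\mapsto(\lift{az},\lift{az'})$ is an injection into the nonzero points of the lattice $\{(s,r)\in\Z^2:rz=sz'\text{ in }\F\}$, which has determinant $p$. Let $N$ be the number of lattice points in $[-\sigma p,\sigma p]^2$. If these points are not collinear, their convex hull splits into at least $N-2\ge N/3$ lattice triangles, each of area at least $p/2$. Hence $N\le24\sigma^2p$. Otherwise the nonzero points, if any, are integer multiples of one lattice point $(s,r)$ in the square. Then $z'/z=r/s$, so there are at most $2\sigma p/\hgt(z'/z)$ of them. Divide by $p-1$.
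\end{proof}

Let $\tau_U(k)$ count the positive divisors of $k$ that are at most $U$. Let $\Delta$ be the least integer such that $\tau_U(\lift z)>\Delta$ for at most an $n^{-12}$ fraction of all $z\in\F^*$.

\begin{lemma}[Few Small Divisors]\label{lem:divisors}
$\Delta\lesssim1$.
\end{lemma}
\begin{proof}
For uniform $z\in\F^*$, the integer $|\lift z|$ is uniform in $\{1,\dots,(p-1)/2\}$, so it is a multiple of $\ell$ with probability at most $1/\ell$. Thus for every fixed integer $j\geq1$,
\[
\Ex_z\tau_U(\lift z)^j\le\sum_{s_1,\dots,s_j\le U}\frac1{\operatorname{lcm}(s_1,\dots,s_j)}\le\sum_{\ell\le U^j}\frac{\tau(\ell)^j}{\ell}\lesssim1 .
\]
By Markov's inequality $\Delta\le n^{13/j}$ for large $n$, and $j$ was arbitrary.
\end{proof}

\begin{definition}[Regularity]
A finite set $R\subseteq\Z$ is \emph{regular} if $\tau_U(x-y)\le\Delta$ for all distinct $x,y\in R$. A multiplier $a$ is \emph{regular} for $X\subseteq\F$ if $\tau_U(\lift{a(x-y)})\le\Delta$ for all distinct $x,y\in X$.
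\end{definition}

Subsets of regular sets are regular. By a union bound, $a$ is regular for $X$ with probability at least $1-n^{-10}$.

\subsection{Clustering by Height}

An element of $\F$ has no canonical numerator and denominator. The next lemma provides them locally.

\begin{lemma}[Clustering]\label{lem:cluster}
Let $S\subseteq\F^*$ have polynomial size, let $Z\ge1$, and let $k\ge1$ be an integer. Then $S$ can be partitioned into $O(|S|^{1/k}\log n)$ \emph{layers}, and each layer into \emph{clusters}, such that:
\begin{itemize}
\item $\hgt(z'/z)>Z$ whenever $z,z'$ lie in different clusters of one layer, and
\item each cluster has a center $o$ with $\hgt(z/o)\le Z^k$ for all $z$ in the cluster.
\end{itemize}
\end{lemma}
\begin{proof}
To build a layer, let $V$ be the set of elements not yet in any layer. Pick $o\in V$ and put $V_i=\{z\in V:\hgt(z/o)\le Z^i\}$. Since $|V_0|\ge1$ and $|V_k|\le|S|$, some $0\le i<k$ satisfies $|V_{i+1}|\le|S|^{1/k}|V_i|$. Make $V_i$ a cluster, delete $V_{i+1}$ from $V$, and repeat until $V$ is empty. If $z\in V_i$ and $z'$ lies in a later cluster of this layer, then $\hgt(z'/o)>Z^{i+1}$, and so $\hgt(z'/z)>Z$. Each layer takes at least an $|S|^{-1/k}$ fraction of the remaining elements, which bounds the number of layers.
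\end{proof}

For $g\colon\F^*\to\mathbb R_{\ge0}$ and $H\ge1$ define
\[
D_Hg(y)=\sum_{1\le r\le H}g(ry),\qquad D_H^*g(y)=\sum_{1\le r\le H}g(y/r).
\]
When $g$ is sparse, the summands behave as if they were orthogonal.

\begin{lemma}[Sums of Dilates]\label{lem:dilate}
If $H$ and the size of the support of $g$ are polynomial, then $\|D_Hg\|_2^2\lesssim H\|g\|_2^2$ and $\|D_H^*g\|_2^2\lesssim H\|g\|_2^2$.
\end{lemma}
\begin{proof}
The substitution $z\mapsto1/z$ exchanges the two claims, so we prove the second. Note that $D_H^*g(y)$ is the sum of $g(z)$ over the pairs $(z,r)$ with $rz=y$. Fix an integer $k$, and apply Lemma~\ref{lem:cluster} to the support $S$ of $g$ with $Z=H$.

First let $g$ be supported on one cluster. After scaling, its center is $1$, and each $z$ in it is a reduced fraction $A/B$ with $B>0$ and $|A|,B\le H^k$. For a pair $(z,r)$ put $d=\gcd(r,B)$. Then $rz$ equals the reduced fraction
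\[
\frac{A'}{B'}=\frac{A\cdot(r/d)}{B/d}.
\]
As $A'$ and $B'$ are polynomial, they are determined by $rz\in\F$. Let $J$ be a power of two, and consider the pairs with $J\le d<2J$. A given $z$ lies in at most $\tau(B)H/J\lesssim H/J$ of them. A given $y$ arises from at most $J\tau(A')\lesssim J$ of them, because the pair is determined by $d$ and the divisor $r/d$ of $A'$. By the Cauchy--Schwarz inequality, these pairs contribute a function of squared norm $\lesssim J\cdot(H/J)\|g\|_2^2$. There are $O(\log n)$ values of $J$, so the claim holds for one cluster.

Different clusters of one layer contribute to disjoint sets of $y$, since $rz=r'z'$ implies $\hgt(z'/z)\le H$. So the claim holds for one layer. The triangle inequality over the layers gives $\|D_H^*g\|_2^2\lesssim|S|^{2/k}H\|g\|_2^2$. This holds for every fixed $k$, which proves the lemma.
\end{proof}

\section{Amplifying a Heavy Bin}\label{sec:amplify}

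Fix a set $X$ of keys. For every $a\in\F^*$ choose a fullest window, with first element $\beta_a$, and let $Y_a\subseteq X$ be the set of $M_a(X)$ keys sent into it. The \emph{position} $\pos_a(x)$ of $x\in Y_a$ is the integer in $[0,p/m]$ that represents $ax-\beta_a$. Let $R_a\subseteq\Z$ be the set of positions. If $a$ is regular for $X$, then $R_a$ is a regular set.

For an integer $1\le b<p$, we group the keys of $Y_a$ into \emph{classes modulo $b$} according to their positions. Two keys $x,y$ of one class satisfy
\begin{equation}\label{eq:divide}
\Big\langle\frac ab(y-x)\Big\rangle=\frac{\pos_a(y)-\pos_a(x)}b,\qquad\text{and hence}\qquad\Big\|\frac ab(y-x)\Big\|\le\frac1{mb}.
\end{equation}

\begin{lemma}[Amplification]\label{lem:amplify}
Let a set $W_c\subseteq X$ be given for every $c\in\F^*$, and let $1\le B<m/2$ and $v>0$. Suppose that a $\delta$ fraction of the multipliers $a$ have the following property: for at least $v$ integers $1\le b\le B$, at least $v$ classes of $Y_a$ modulo $b$ meet $W_{a/b}$. Then
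\[
\Ex_c|W_c|\gtrsim\delta v^3/B .
\]
\end{lemma}
\begin{proof}
Let $I_c$ be the set of $b\le B$ for which at least $v$ classes of $Y_{cb}$ modulo $b$ meet $W_c$. For each $b$ the map $c\mapsto cb$ permutes $\F^*$, so $\Ex_c|I_c|\ge\delta v$. Fix $c$. For each $b\in I_c$ choose a set $V_b\subseteq W_c\cap Y_{cb}$ of at least $v$ keys from distinct classes modulo $b$.

We claim that $|V_b\cap V_{b'}|\le\gcd(b,b')$. For $x,y\in V_b\cap V_{b'}$ put $j=\pos_{cb}(y)-\pos_{cb}(x)$ and $j'=\pos_{cb'}(y)-\pos_{cb'}(x)$. Then $b'j\equiv bj'\pmod p$ and $|b'j-bj'|\le2Bp/m<p$. Hence $b'j=bj'$, and $j$ is divisible by $b/\gcd(b,b')$. So the values of $\pos_{cb}$ on $V_b\cap V_{b'}$ agree modulo $b/\gcd(b,b')$ and are distinct modulo $b$. This proves the claim, including the case $b=b'$.

We have $\sum_{b'\le B}\gcd(b,b')\le\tau(b)B\lesssim B$. By the Cauchy--Schwarz inequality,
\[
(v|I_c|)^2\le\Big(\sum_{b\in I_c}|V_b|\Big)^2\le|W_c|\sum_{b,b'\in I_c}|V_b\cap V_{b'}|\lesssim|W_c|\,|I_c|\,B .
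\]
Thus $|W_c|\gtrsim v^2|I_c|/B$, and we average over $c$.
\end{proof}

To apply this lemma we need the keys to spread over many classes.

\begin{lemma}[Class Sizes]\label{lem:sizes}
Let $R\subseteq\Z$ be regular, and let $q\le Q\le|R|\le n$. Choose $x\in R$ and a prime $\ell\in[Q,2Q]$ uniformly and independently, and let $R'=\{y\in R:y\equiv x\pmod\ell\}$. With probability at least $1-3/\log n$,
\begin{equation}\label{eq:sizes}
\frac{|R|}{Q\log n}\le|R'|\le\Big(1+\frac{\Delta|R|}{\pi_Q}\Big)\log n\lesssim\frac{|R|}Q .
\end{equation}
\end{lemma}
\begin{proof}
There are at most $2Q$ classes, so the lower bound fails with probability at most $2/\log n$. For $y\ne x$, at most $\Delta$ of the primes divide $y-x$. Hence $\Ex|R'|\le1+\Delta|R|/\pi_Q$, and the upper bound fails with probability at most $1/\log n$.
\end{proof}

\section{Hashing Unstructured Sets}\label{sec:unstructured}

In this section we bound the load of a set of small energy.

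\begin{theorem}[Load of Unstructured Sets]\label{thm:unstructured}
If $E(X)\le n^3/K^2$, then $\Ex_aM_a(X)\lesssim q^3K$.
\end{theorem}

\subsection{Counting Triples of Small Height}

Let $T(H)$ be the number of triples $(x,y,z)$ of distinct keys of $X$ with $\hgt\big(\frac{z-x}{y-x}\big)\le H$. As in~\cite{ABF23}, the energy controls the number of solutions of each linear equation. Summing over the equations would give $T(H)=O(H^2\sqrt{nE(X)})$. We save a factor of $H$ in the main term.

\begin{lemma}[Triples of Small Height]\label{lem:triples}
For polynomial $H\ge1$ we have $T(H)\lesssim H\sqrt{nE(X)}+H^2n^{3/2}$.
\end{lemma}
\begin{proof}
Each such triple satisfies an equation $r_1x+r_2y+r_3z=0$ with integers $0<|r_i|\le2H$ and $r_1+r_2+r_3=0$. The number of solutions of one equation is
\[
\Ex_\xi f(r_1\xi)f(r_2\xi)f(r_3\xi)\le\tfrac12\Ex_\xi\big(|f(r_1\xi)|^2+|f(r_2\xi)|^2\big)|f(r_3\xi)| .
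\]
Any two coefficients determine the third, and $|f|$ is even. Therefore
\[
T(H)\le4\sum_{1\le r,s\le2H}\Ex_\xi|f(r\xi)|^2|f(s\xi)|=4\Ex_\xi G(\xi)|f(\xi)|,\quad\text{where}\quad G(\xi)=\sum_{1\le r,s\le2H}|f(r\xi/s)|^2 .
\]
Expanding the squares gives $G(\xi)=\sum_yw(y)e(y\xi)$ with $w(y)=\sum_{r,s}\rep_X(ys/r)$. Here $w(0)\le4H^2n$, and on $\F^*$ we have $w=D_{2H}D_{2H}^*\rep_X$. Two applications of Lemma~\ref{lem:dilate} give
\[
\Ex_\xi G(\xi)^2=\|w\|_2^2\lesssim H^4n^2+H^2E(X).
\]
The lemma follows from the Cauchy--Schwarz inequality and~\eqref{eq:moments}.
\end{proof}

\subsection{Counting Crowded Keys}

A key $x\in X$ is \emph{$\sigma$-crowded} under $c$ if at least $q$ other keys $y\in X$ satisfy $\|c(y-x)\|\le\sigma$.

\begin{lemma}[Few Crowded Keys]\label{lem:crowded}
Let $E(X)\le n^3/K^2$ and $n^{-3}\le\sigma\le1/n$. Then the expected number of $\sigma$-crowded keys is $\lesssim n^3\sigma^2+n^2\sigma/K$.
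\end{lemma}
\begin{proof}
Irregular multipliers contribute at most $n^{-9}\le n^3\sigma^2$, so we only consider regular $c$. Let $Z=1/(3\sigma)$ and $k=\lceil3/\gamma\rceil$, so that $Z^k\le n^{3k}\le U$. For each key $x$, and independently of $c$, apply Lemma~\ref{lem:cluster} to $S_x=(X-x)\setminus\{0\}$. This gives $O(n^{\gamma/3}\log n)$ layers. Write each $z\in S_x$ as $z=oA_z/B_z$, where $o$ is the center of its cluster, the integers $A_z$ and $B_z>0$ are coprime, and $|A_z|,B_z\le U$.

We claim that if $x$ is $\sigma$-crowded under a regular $c$, then one of the following holds.
\begin{enumerate}
\item[(i)] There are $z,z'\in S_x$ with $\|cz\|,\|cz'\|\le\sigma$ and $\hgt(z'/z)>Z$.
\item[(ii)] There are distinct $z,z'\in S_x$ with $\|cz\|,\|cz'\|\le\sigma$ and $\hgt(z'/z)\le K$.
\item[(iii)] There are $z\in S_x$ and an integer $s$ dividing $A_z$ with $\|cz/s\|\le\sigma/K$.
\end{enumerate}
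Since $x$ is crowded, some layer contains a set $V$ of at least $n^{\gamma/2}$ elements $z$ with $\|cz\|\le\sigma$. Suppose that (i) fails. Then $V$ lies in one cluster. For $z,z'\in V$, write $z'/z=r/s$ with $|r|,|s|\le Z$. By~\eqref{eq:exact} we have $s\lift{cz'}=r\lift{cz}$. Also $sA_{z'}B_z=rA_zB_{z'}$, because both sides are polynomial and they are congruent. Together these give the integer identity
\begin{equation}\label{eq:ratio}
\lift{cz'}A_zB_{z'}=\lift{cz}A_{z'}B_z .
\end{equation}
So $B_{z'}$ divides $\lift{cz}B_z$. It is therefore the product of a divisor of $\lift{cz}$ that is at most $U$ and a divisor of $B_z$. Fixing $z$, we see that $B_{z'}$ takes at most $\Delta\tau(B_z)\lesssim1$ values as $z'$ ranges over $V$.

Hence there are distinct $z,z'\in V$ with $B_z=B_{z'}$. For these, let $s=A_z/\gcd(A_z,A_{z'})$ and $r=A_{z'}/\gcd(A_z,A_{z'})$, so that $z'/z=r/s$. If $\max(|r|,|s|)\le K$, then (ii) holds. Otherwise we use~\eqref{eq:ratio}, which reads $s\lift{cz'}=r\lift{cz}$. As $r$ and $s$ are coprime, there is an integer $j$ with $\lift{cz}=sj$ and $\lift{cz'}=rj$. This integer represents $cz/s$ and satisfies $|j|\le\sigma p/K$. So (iii) holds, and the claim is proved.

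We now sum the probabilities of the three events over all $x$. By Lemma~\ref{lem:two}, event (i) contributes $O(n^3\sigma^2)$. In (iii) there are $\lesssim n^2$ choices of $(x,z,s)$, so by~\eqref{eq:one} it contributes $\lesssim n^2\sigma/K$. For (ii), group the triples $(x,x+z,x+z')$ by the least power of two $H$ that bounds their height. Lemmas~\ref{lem:two} and~\ref{lem:triples} bound the contribution by
\[
O\Big(n^3\sigma^2+\sigma\sum_{H=2^i\le2K}\frac{T(H)}H\Big)\lesssim n^3\sigma^2+\sigma\sqrt{nE(X)}+\sigma Kn^{3/2}.
\]
Each of the last two terms is at most $n^2\sigma/K$, since $E(X)\le n^3/K^2$ and $K\le n^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unstructured}]
Let $q^3K\le L\le n$, and let $\delta_L$ be the probability that $a$ is regular and $L\le M_a(X)<2L$. Put $Q=L/q^2$ and $\sigma=1/(mQ)$, and let $W_c$ be the set of $\sigma$-crowded keys under $c$.

Fix such an $a$ and apply Lemma~\ref{lem:sizes} to $R_a$. For at least half of the primes $b\in[Q,2Q]$, at least half of the keys of $Y_a$ lie in classes that satisfy~\eqref{eq:sizes}. There are $\gtrsim Q$ such primes, and by the upper bound in~\eqref{eq:sizes} each has $\gtrsim Q$ such classes. Each such class has at least $q^2/\log n\ge q+1$ keys, so by~\eqref{eq:divide} it is contained in $W_{a/b}$.

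Lemma~\ref{lem:amplify} with $B=2Q<m/2$ and Lemma~\ref{lem:crowded} now give $\delta_LQ^2\lesssim n^3\sigma^2+n^2\sigma/K$. We have $n^3/m^2\le n^2/m=K^4$ and $Q\ge K$. Therefore
\[
\delta_L\lesssim\frac{K^4}{Q^4}+\frac{K^3}{Q^3}\lesssim\frac{q^6K^3}{L^3},
\]
and so $L\delta_L\lesssim K$. Summing over the $O(\log n)$ values $L=2^iq^3K\le n$ gives
\[
\Ex_aM_a(X)\le q^3K+n\cdot n^{-10}+\sum_L2L\delta_L\lesssim q^3K.\qedhere
\]
\end{proof}

\section{Reducing Heavy Bins to Progressions}\label{sec:progressions}

This section makes no assumption on the energy. We compare $M_a(X)$ with the following quantity.

\begin{definition}[Progression Load]
Let $P_a(X)$ be the maximum of $|X\cap\{x,x+d,\dots,x+Nd\}|$ over all $x\in\F$, $d\in\F^*$ and integers $1\le N\le U$ such that $\|ad\|\le1/(mN)$.
\end{definition}

Like $M_a$, the progression load is subadditive.

\begin{theorem}[Heavy Bins Are Progressions]\label{thm:progressions}
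Every set $X$ of keys satisfies
\[
\Ex_aM_a(X)\lesssim q^5K+q\,\Ex_aP_a(X).
\]
\end{theorem}

\subsection{Scattered Sets}

We first study regular sets of integers.

\begin{lemma}[Common Denominators]\label{lem:denominator}
Let $R\subseteq\Z$ be regular, let $x,x'\in R$ be distinct, and let $Z\le U$. Let $V\subseteq R$ be such that for every $y\in V$, the reduced fraction $\frac{y-x}{x'-x}$ has numerator and denominator at most $Z$ in absolute value. Then some arithmetic progression with at most $2Z+1$ terms contains at least $|V|/\Delta$ elements of $V$.
\end{lemma}
\begin{proof}
Each denominator divides $x'-x$, so the denominators take at most $\Delta$ values. The elements with denominator $s$ lie in $\{x+j(x'-x)/s:j\in\Z,\ |j|\le Z\}$.
\end{proof}

\begin{definition}[Scattered Set]
Let $0\le j\le\kappa$. A nonempty finite set $R\subseteq\Z$ is \emph{$j$-scattered} if every arithmetic progression of integers with at most $n^{4\cdot3^{\kappa-j}}$ terms contains at most $n^{-\gamma/3^j}|R|$ elements of $R$.
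\end{definition}

The next lemma is the heart of this section. It shows that a random residue class of a scattered set is again scattered, with weaker parameters.

\begin{lemma}[Classes Stay Scattered]\label{lem:scattered}
Let $0\le j<\kappa$, and let $R$ be regular and $j$-scattered, with $q^{9/2}\le|R|\le n$. Let $R'$ be the random class from Lemma~\ref{lem:sizes} with $Q=q$. With probability at least $1-4/\log n$, the class $R'$ satisfies~\eqref{eq:sizes} and is $(j+1)$-scattered.
\end{lemma}
\begin{proof}
Put $Z=n^{4\cdot3^{\kappa-j-1}}$ and $\eta=n^{-\gamma/3^{j+1}}\ge q^{-1/3}$. By assumption, no progression with at most $Z^3$ terms contains more than $\eta^3|R|$ elements of $R$. Call a pair $(\ell,R')$ \emph{bad} if $R'$ satisfies~\eqref{eq:sizes} but is not $(j+1)$-scattered. By Lemma~\ref{lem:sizes}, it suffices to show that the random pair is bad with probability less than $1/\log n$. Suppose otherwise.

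For each bad pair choose a subset of $R'$ that has more than $\eta|R'|$ elements and lies in a progression with at most $Z$ terms. We call these subsets \emph{lines}, and we regard lines of different pairs as different. There are at most $4q^2$ lines. Each has at least $\eta|R|/(q\log n)\ge2$ elements.

\emph{Finding a point on many lines.} Let $\mu=\eta/(2\log n)$. The sizes of the lines sum to at least $2\mu\pi_q|R|$, and each element lies on at most $\pi_q$ lines, one per prime. So at least $\mu|R|$ elements lie on at least $\mu\pi_q$ lines each. At most $16q^4$ elements are the only common element of some two lines, and $16q^4<\mu|R|$ for large $n$. Hence there is an $x\in R$ on lines $\Lambda_1,\dots,\Lambda_s$, with $s\ge\mu\pi_q$, such that any two of them share an element other than $x$.

\emph{The union of these lines is large.} Let $V=\Lambda_1\cup\dots\cup\Lambda_s$. The lines $\Lambda_i$ belong to distinct primes. If $y\ne x$ lies on $\Lambda_i$, then the prime of $\Lambda_i$ divides $y-x$. So $y$ lies on at most $\Delta$ of these lines, and
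\[
|V|\ge\frac1\Delta\sum_{i=1}^s(|\Lambda_i|-1)\gtrsim\eta^2|R| .
\]

\emph{The lines merge.} Let $d_i$ be the common difference of the progression containing $\Lambda_i$. Every element of $\Lambda_i$ has the form $x+rd_i$ with an integer $|r|\le Z$. The second common element of $\Lambda_1$ and $\Lambda_i$ shows that $d_i/d_1$ is a ratio of two nonzero integers of absolute value at most $Z$. Fix $x'\in\Lambda_1\setminus\{x\}$. Then for every $y\in V$, the fraction $\frac{y-x}{x'-x}$ has numerator and denominator at most $Z^2$ in absolute value. By Lemma~\ref{lem:denominator}, a progression with at most $2Z^2+1\le Z^3$ terms contains $\gtrsim\eta^2|R|$ elements of $R$. Since $1/\eta$ is a fixed positive power of $n$, this exceeds $\eta^3|R|$ for large $n$, a contradiction.
\end{proof}

\subsection{Heavy Bins Are Rarely Scattered}

\begin{lemma}[Scattered Bins]\label{lem:rare}
Let $q^5\le L\le n$. Let $\delta_L$ be the probability that $a$ is regular, $L\le M_a(X)<2L$, and $R_a$ is $0$-scattered. Then $\delta_L\lesssim q^{20}K^4/L^4$.
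\end{lemma}
\begin{proof}
Let $k$ be the largest integer with $q^{k+4}\le L$. Then $1\le k\le\kappa$ and $q^k>L/q^5$. Put $\sigma=1/(mq^k)\ge n^{-3}$. Let $W_c$ be the set of keys $x$ for which there are $y,z\in X\setminus\{x\}$ with
\[
\|c(y-x)\|\le\sigma,\qquad\|c(z-x)\|\le\sigma,\qquad\hgt\Big(\frac{z-x}{y-x}\Big)>\frac1{3\sigma}.
\]
Lemma~\ref{lem:two} gives $\Ex_c|W_c|=O(n^3\sigma^2)$. We obtain a lower bound from Lemma~\ref{lem:amplify}.

Fix a multiplier $a$ counted by $\delta_L$. Choose an element of $R_a$ and primes $\ell_1,\dots,\ell_k\in[q,2q]$, all uniformly and independently. Let $R^{(j)}$ consist of the elements of $R_a$ that agree with the chosen one modulo each of $\ell_1,\dots,\ell_j$. Conditioned on these primes and on $R^{(j)}$, the chosen element is uniform in $R^{(j)}$. So we can apply Lemma~\ref{lem:scattered} to $R^{(0)},\dots,R^{(k-1)}$ in turn. Its size condition holds as long as the earlier applications succeed, because then
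\[
|R^{(j)}|\ge\frac L{(q\log n)^j}\ge\frac{q^5}{(\log n)^\kappa}\ge q^{9/2}\qquad\text{for }j<k .
\]
Thus with probability $1-o(1)$ the primes are distinct, and $R^{(k)}$ is a $k$-scattered class modulo $b=\ell_1\cdots\ell_k$ of size $\lesssim|R_a|/q^k$.

Consequently, for at least half of the tuples of primes, the primes are distinct and such classes cover at least half of $R_a$. These tuples give at least $\pi_q^k/(2\cdot k!)\gtrsim q^k$ different integers $b\in[q^k,(2q)^k]$. Each of them has $\gtrsim q^k$ classes that are $k$-scattered.

We claim that each such class, viewed as a set of keys, meets $W_c$ for $c=a/b$. A scattered set has more than one element, so we may fix distinct keys $x,y$ in the class. By~\eqref{eq:divide}, every key $z$ of the class satisfies $\|c(z-x)\|\le\sigma$. Suppose that $x\notin W_c$. Then $\hgt(\frac{z-x}{y-x})\le1/(3\sigma)$ for every $z\ne x$ in the class. By~\eqref{eq:exact} and~\eqref{eq:divide}, each fraction
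\[
\frac{\pos_a(z)-\pos_a(x)}{\pos_a(y)-\pos_a(x)}=\frac{\lift{c(z-x)}}{\lift{c(y-x)}}
\]
has, in lowest terms, numerator and denominator at most $n^3$ in absolute value. By Lemma~\ref{lem:denominator}, a $1/\Delta$ fraction of the positions in the class lie in a progression with at most $2n^3+1\le n^4$ terms. As $\Delta\lesssim1$, this contradicts that the class is $k$-scattered. The claim follows.

Finally, apply Lemma~\ref{lem:amplify} with $B=(2q)^k\le2^\kappa n/q^4<m/2$ and $v\gtrsim q^k$. It gives $\delta_Lq^{2k}\lesssim n^3\sigma^2$, and therefore
\[
\delta_L\lesssim\frac{n^3}{m^2q^{4k}}\le\frac{q^{20}K^4}{L^4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:progressions}]
Suppose that $M_a(X)\ge q^5K$ and that $R_a$ is not $0$-scattered. Then some progression with at most $U$ terms contains more than $M_a(X)/q>1$ positions. Shorten it so that both ends are positions. If it now has $N+1$ terms and common difference $d_0>0$, then $Nd_0\le p/m$. The corresponding keys lie in a progression in $\F$ with difference $d=d_0/a$, and $\|ad\|\le1/(mN)$. Hence $M_a(X)\le qP_a(X)$.

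All other multipliers are irregular, or have $M_a(X)<q^5K$, or are counted in Lemma~\ref{lem:rare}. Summing over $L=2^iq^5K\le n$, we get
\[
\Ex_aM_a(X)\le q\Ex_aP_a(X)+n^{-9}+q^5K+\sum_L2L\delta_L .
\]
The sum has $O(\log n)$ terms, and each is $\lesssim q^{20}K^4/L^3\le q^5K$.
\end{proof}

\section{Energy Reduction for Hashing}\label{sec:energy}

We now construct the decomposition that connects the previous two sections.

\begin{theorem}[Energy Reduction]\label{thm:energy}
Every set $X$ of keys has a partition $X=S\cup X^*$, not depending on the multiplier, such that
\[
\Ex_aP_a(S)\lesssim K\qquad\text{and}\qquad E(X^*)\le n^3/K^2 .
\]
\end{theorem}

\subsection{Halving the Energy}

\begin{lemma}[One Round]\label{lem:round}
Every nonempty set $X$ of keys has a subset $S$ such that
\[
E(X\setminus S)\le E(X)/2\qquad\text{and}\qquad\Ex_aP_a(S)\lesssim\sqrt{n^3/E(X)} .
\]
\end{lemma}
\begin{proof}
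Write $E=E(X)$. For $x\in\F$ define the weight
\[
\omega(x)=\#\{(x_1,x_2,x_3)\in X^3:x+x_1=x_2+x_3\}=\Ex_\xi f(\xi)^2\overline{f(\xi)}\,e(-x\xi),
\]
and let $S=\{x\in X:\omega(x)\ge E/(2n)\}$. Then $E(X\setminus S)\le\sum_{x\in X\setminus S}\omega(x)\le E/2$.

To bound the progression load, put $\psi(y)=\Ex_\xi|f(\xi)|^3e(-y\xi)$. This function is real and even. By~\eqref{eq:moments}, the Cauchy--Schwarz inequality and Parseval's identity,
\begin{equation}\label{eq:psi}
\psi(0)\le\sqrt{nE},\qquad\|\psi\|_2^2=\Ex_\xi|f(\xi)|^6\le n^2E .
\end{equation}
Let $g\colon\F^*\to\mathbb R_{\geq 0}$ agree with $|\psi|$ on the set
\[
\{jz/N:z\in(X-X)\setminus\{0\},\ 1\le j\le4U,\ 1\le N\le U\},
\]
and vanish elsewhere. This set has polynomial size.

\emph{The weight of one progression.} Suppose that $P_a(S)\ge2$, and let $\{x,x+d,\dots,x+Nd\}$ attain the maximum. Shortening a progression preserves the condition $\|ad\|\le1/(mN)$. So we may assume that both ends lie in $S$, and hence that $Nd\in(X-X)\setminus\{0\}$. Let $J$ be the power of two with $N\le J<2N$, and let $\phi(j)=\max\{0,1-|j|/(2J)\}$ for $j\in\Z$. Then $\phi(j)\ge1/2$ for $0\le j\le N$, and the Fej\'er kernel $\Phi(\xi)=\sum_j\phi(j)e(-j\xi)$ is nonnegative. Therefore
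\begin{align*}
\frac E{4n}P_a(S)\le\sum_j\phi(j)\,\omega(x+jd)&=\Ex_\xi f(\xi)^2\overline{f(\xi)}\,e(-x\xi)\,\Phi(d\xi)\\
&\le\Ex_\xi|f(\xi)|^3\Phi(d\xi)=\sum_j\phi(j)\psi(jd)\le\psi(0)+2D_{2J}g(d).
\end{align*}
The right-hand side does not depend on the starting point $x$.

\emph{The worst difference.} We have $\|ad\|\le2/(mJ)$. Hence $D_{2J}g(d)\le\sqrt{\Gamma_a}$, where
\[
\Gamma_a=\sum_{J=2^i\le2U}\ \sum_{\substack{d\in\F^*\\ \|ad\|\le2/(mJ)}}\big(D_{2J}g(d)\big)^2 .
\]
By~\eqref{eq:one}, Lemma~\ref{lem:dilate}, \eqref{eq:psi} and $m\ge n$,
\[
\Ex_a\Gamma_a\lesssim\sum_{J=2^i\le2U}\frac{\|D_{2J}g\|_2^2}{mJ}\lesssim\frac{\|\psi\|_2^2}m\le nE .
\]
Including the case $P_a(S)\le1$, we conclude that
\[
\Ex_aP_a(S)\le1+\frac{4n}E\Big(\psi(0)+2\sqrt{\Ex_a\Gamma_a}\Big)\lesssim1+\sqrt{n^3/E}.
\]
Since $E\le n^3$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
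While the energy of the current set exceeds $n^3/K^2$, remove the subset given by Lemma~\ref{lem:round}. The energy at least halves each time, so there are $O(\log n)$ rounds. Each removed subset has expected progression load $\lesssim K$. By subadditivity, so does their union $S$. Let $X^*$ be the remaining set.
\end{proof}

\subsection{Assembling the Proof}

\begin{proof}[Proof of Theorems~\ref{thm:window} and~\ref{thm:main}]
Suppose that Theorem~\ref{thm:window} fails for some $\eps>0$. Take a sequence of counterexamples as in Section~\ref{sec:prelim}, and fix $0<\gamma<\min\{\eps/5,1/10\}$. Split $X=S\cup X^*$ by Theorem~\ref{thm:energy}. Theorem~\ref{thm:progressions} gives $\Ex_aM_a(S)\lesssim q^5K$, and Theorem~\ref{thm:unstructured} gives $\Ex_aM_a(X^*)\lesssim q^3K$. By subadditivity,
\[
\Ex_aM_a(X)\le n^{5\gamma+o(1)}K .
\]
This is less than $n^\eps K$ for large $n$, a contradiction. So Theorem~\ref{thm:window} holds, and we saw in Section~\ref{sec:prelim} that it implies Theorem~\ref{thm:main}.
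\end{proof}

\section{Dilates and Other Moduli}\label{sec:transfer}

We now drop the asymptotic conventions and allow any $m\ge n$. The case $n=1$ is trivial, so let $n\ge2$. Let $X\subseteq\{0,\dots,u-1\}$, and let $M(\theta)$ be as in Theorem~\ref{thm:real}. For a prime $p\ge u$ we have $M(a/p)=M_a(X)$. Moreover,
\begin{equation}\label{eq:stable}
M(\theta)\le2M(\theta')\qquad\text{whenever }|\theta-\theta'|\le\frac1{um}.
\end{equation}
Indeed, passing from $\theta$ to $\theta'$ moves all points in the same direction by at most $1/m$. The points of one arc of length $1/m$ thus end up in two such arcs.

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Translating $X$ does not change $M(\theta)$, so we may assume that $X\subseteq\{0,\dots,u-1\}$ for some $u$. Choose a prime $p\ge\max\{um,n^C\}$, with $C$ from Theorem~\ref{thm:window}. Round $\theta$ down to a multiple of $1/p$ and use~\eqref{eq:stable}. This gives
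\[
\int_0^1M(\theta)\,d\theta\le\frac2p\sum_{a=0}^{p-1}M(a/p)\le\frac{2n}p+2Cn^\eps K.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:other}]
Let $I=\int_0^1M(\theta)\,d\theta$. By Theorem~\ref{thm:real} with $\eps/2$ we have $I=O_\eps(n^{\eps/2}K)$. For every integer $Q\ge um$, \eqref{eq:stable} gives
\[
\frac1Q\sum_{a=0}^{Q-1}M(a/Q)\le2I .
\]
With $Q=p$ this shows that $\Ex_aM_a(X)=O(I)$, and (a) follows as in Section~\ref{sec:prelim}. For (c), take $Q=2^w$. The maximum load of multiply-shift is at most $M(a/Q)$, and restricting to odd $a$ at most doubles the average.

For (b), it suffices to bound the average of $\Ex_aM_a(X)$ over the primes $p\in[P,2P]$. If $P\ge n^C$, then Theorem~\ref{thm:window} applies to each prime. If $m>2P$, then every window has one element. So assume that $P<n^C$ and $m\le2P$. The fractions $a/p$ with $1\le a<p$ are pairwise at distance at least $1/(4P^2)$, and $1/(4P^2)\le1/(um)$. Applying~\eqref{eq:stable} on the disjoint intervals $[a/p,\,a/p+1/(4P^2))$ gives
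\[
\sum_p\sum_{a=1}^{p-1}M(a/p)\le8P^2I .
\]
Each pair $(p,a)$ has probability $O(\log P/P^2)$. The average is therefore $O(I\log P)=O_\eps(I\log n)=O_\eps(n^\eps K)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABF23}
A.~Abboud, K.~Bringmann and N.~Fischer.
Stronger 3-SUM lower bounds for approximate distance oracles via additive combinatorics.
In \emph{STOC}, 2023.

\bibitem{AVW26}
J.~Alman and V.~Vassilevska Williams.
Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs.
arXiv:2610.06783, 2026.

\bibitem{ADMPT99}
N.~Alon, M.~Dietzfelbinger, P.~B.~Miltersen, E.~Petrank and G.~Tardos.
Linear hash functions.
\emph{J. ACM} 46(5):667--683, 1999.

\bibitem{AP92}
N.~Alon and Y.~Peres.
Uniform dilations.
\emph{Geom. Funct. Anal.} 2:1--28, 1992.

\bibitem{AP90}
B.~Awerbuch and D.~Peleg.
Sparse partitions.
In \emph{FOCS}, 1990.

\bibitem{BCKKW26}
A.~Bakshi, A.~Conway, H.~Koml\'os, W.~Kuszmaul and A.~Westover.
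Lower bounds for linear hashing via arithmetic Kakeya.
arXiv:2608.24866, 2026.

\bibitem{CW79}
J.~L.~Carter and M.~N.~Wegman.
Universal classes of hash functions.
\emph{J. Comput. Syst. Sci.} 18(2):143--154, 1979.

\bibitem{DHKP97}
M.~Dietzfelbinger, T.~Hagerup, J.~Katajainen and M.~Penttonen.
A reliable randomized algorithm for the closest-pair problem.
\emph{J. Algorithms} 25:19--51, 1997.

\bibitem{DH86}
T.~Dyer and G.~Harman.
Sums involving common divisors.
\emph{J. London Math. Soc.} 34:1--11, 1986.

\bibitem{Gal49}
I.~S.~G\'al.
A theorem concerning Diophantine approximations.
\emph{Nieuw Arch. Wiskunde} 23:13--38, 1949.

\bibitem{JKZ25}
M.~Jaber, V.~M.~Kumar and D.~Zuckerman.
Linear hashing is optimal.
In \emph{STOC}, 2025. arXiv:2505.14061.

\bibitem{JX23}
C.~Jin and Y.~Xu.
Removing additive structure in 3SUM-based reductions.
In \emph{STOC}, 2023.

\bibitem{Knudsen19}
M.~B.~T.~Knudsen.
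Linear hashing is awesome.
\emph{SIAM J. Comput.} 48(2):736--741, 2019. Preliminary version in \emph{FOCS}, 2016.

\bibitem{KS15}
M.~B.~T.~Knudsen and M.~St\"ockel.
Quicksort, largest bucket, and min-wise hashing with limited independence.
In \emph{ESA}, 2015.

\bibitem{KRS00}
S.~V.~Konyagin, I.~Z.~Ruzsa and W.~Schlag.
On uniformly distributed dilates of finite integer sequences.
\emph{J. Number Theory} 82:165--187, 2000.

\bibitem{Montgomery94}
H.~L.~Montgomery.
\emph{Ten Lectures on the Interface Between Analytic Number Theory and Harmonic Analysis}.
American Mathematical Society, 1994.

\bibitem{Westover23}
A.~Westover.
On the relationship between several variants of the linear hashing conjecture.
arXiv:2307.13016, 2023.

\bibitem{Zamir26}
O.~Zamir.
Preprint on lower bounds for linear hashing, 2026, as cited in~\cite{BCKKW26}.

\end{thebibliography}

\end{document}
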